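# An exact variational formula for the partially asymmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** The height function of the totally asymmetric exclusion process is the minimum of the initial profile plus a random kernel. This identity fails as soon as particles may jump backwards. We show that it is restored exactly, in distribution, once an independent $q$-geometric variable is subtracted from the height. We prove: (a) the formula, for every initial condition, every finite set of space-time points, and arbitrary bond rates with a constant ratio of backward to forward jumps; (b) that the shift is the smallest possible and that the constant ratio is necessary; (c) comparison inequalities, among them the optimality of balanced initial conditions for the mean current. The proof rests on a cone of functions built from quantum group singlets.

## 1 Introduction

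### 1.1 Motivations

The height function of the totally asymmetric simple exclusion process (TASEP) satisfies

$$h_t(x)=\min_{y\in\mathbb Z}\,[\,h_0(y)+K(y)\,],\tag{1.1}$$

where the random function $K$ depends on $(x,t)$ but not on $h_0$. This microscopic Hopf–Lax formula gives hydrodynamic limits without any knowledge of the invariant measures [Se1, Re]. It is the basic tool for slow bonds and disorder [Se2, BB], and its scaling limit is the variational formula of the KPZ fixed point [MQR]. It also makes the height a concave function of the initial profile. Convexity of this kind lies behind the extremal results of queueing theory [Ha, AGH].

The proof of (1.1) uses that a forward jump commutes with taking the minimum of two profiles. A backward jump does not. The variational method has therefore been confined, in its exact form, to totally asymmetric dynamics.

The problem we solve is whether (1.1) has an exact counterpart for the partially asymmetric process (ASEP). We know of no earlier such formula, even for homogeneous rates.

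### 1.2 Models and abbreviations

Throughout, $p+q=1$ and $\theta=q/p\in(0,1)$. We consider two models.

- **ASEP$(\theta,c)$.** Particles cross the bond $y$ to the right at rate $c_yp$ and to the left at rate $c_yq$. The conductances $c_y\ge0$ are bounded and otherwise arbitrary.
- **Scheduled exclusion.** The bonds are updated at prescribed times. Conditioning ASEP$(\theta,c)$ on its Poisson clocks gives such a process.

### 1.3 Variational and algebraic structure of ASEP

Two substitutes for (1.1) are known.

The first is asymptotic. For homogeneous rates, the height converges to the KPZ fixed point and the colored process to the directed landscape [QS, ACH1, ACH2]. Thus (1.1) holds up to an error that is negligible on the scale $t^{1/3}$.

The second is the microscopic concavity of Balázs and Seppäläinen [BS, Theorem 3.1], which is the exact result closest to ours. It compares second class particles in two configurations, one of which contains the other.

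On the algebraic side, the generator of each bond commutes with the action of the quantum group of $\mathfrak{su}(2)$. This yields self-duality [Sch, BCS, CFG], for any conductances. We use the symmetry through its two-site singlets, which obey the Temperley–Lieb relations [TL]. Nachtergaele, Spitzer and Starr [NSS] used the signs of the XXZ Hamiltonian in a basis of such singlets to order its energy levels. Our invariant cone relies on the same positivity. We convert it into a probability measure by Möbius inversion, as in the theory of totally monotone capacities [Ch, Ro].

### 1.4 Informal description of main results

**(a) Variational formula.** Let $\chi$ be an independent variable with $\mathbb P(\chi\le k)=\prod_{j>k}(1-\theta^j)$. There is a random function $K$ such that, for every initial profile,

$$h_t(x)-\chi\ \overset{d}{=}\ \min_y\,[\,h_0(y)+K(y)\,].$$

The variable $\chi$ depends only on $\theta$. It is familiar from distributional identities for solvable KPZ models [IMS]. The formula is an identity in law for each $h_0$, and we do not claim a pathwise version.

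**(b) Optimality.** Every shift that works for all schedules is the sum of $\chi$ and an independent variable. If two adjacent bonds have different ratios $\theta$, then no integrable shift works.

**(c) Comparison inequalities.** The mean height is a supermodular and concave function of the initial profile. Among initial laws with given one-site densities, the balanced one maximizes the mean current through every bond at every time. The mean current on a ring is at least that of the periodically extended system on $\mathbb Z$.

### 1.5 Organization of the paper

Section 2 defines the processes. Section 3 states the formula, describes its kernel and discusses its optimality. Section 4 contains the applications. The algebraic construction and the proof of the formula are in Section 5.

## 2 The exclusion process ASEP$(\theta,c)$

### 2.1 Basic notation

A *profile* is a function $h:\mathbb Z\to\mathbb Z$ with

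$$\eta_y:=h(y-1)-h(y)\in\{0,1\}.$$

We read $\eta_y$ as the occupation of the site $y$. The set $\mathcal H$ of profiles is closed under pointwise minimum $\wedge$, pointwise maximum $\vee$, and addition of integers. The *wedge* $W_z(y)=(z-y)^+$ has particles exactly at the sites $y\le z$.

The bond $y$ joins the sites $y$ and $y+1$, and $e_y$ is the indicator function of $\{y\}$. A profile $h$ is *raisable* at $y$ if $h+e_y\in\mathcal H$, that is, if $\eta_y\eta_{y+1}$ is the word $10$. It is *lowerable* at $y$ if this word is $01$. The function

$$\tilde h(y)=2h(y)+y$$

has increments $\pm1$. Its local minima are the raisable bonds and its local maxima are the lowerable ones. In particular, two raisable bonds are never adjacent, and neither are two lowerable bonds.

For $F:\mathcal H\to\mathbb R$ and $h$ raisable at $y$, put $\nabla_yF(h)=F(h+e_y)-F(h)$. Let $U_y$ raise a profile at $y$ when this is possible, and leave it unchanged otherwise. Let $D_y$ lower it in the same way. The *update* of the bond $y$ is the operator

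$$P_yF=p\,F\circ U_y+q\,F\circ D_y .$$

Note that $P_yF(h)$ does not depend on $h(y)$.

Finally, set

$$\varphi(k)=\prod_{j>k}(1-\theta^j),\qquad k\in\mathbb Z .$$

This function vanishes for $k<0$, increases to $1$, and satisfies

$$\varphi(k)=(1-\theta^{k+1})\,\varphi(k+1).\tag{2.1}$$

We write $\chi,\chi_1,\chi_2,\dots$ for independent variables with distribution function $\varphi$, independent of everything else. They have exponential tails, since $\mathbb P(\chi=k)=\theta^k\varphi(k)$.

### 2.2 The process

**Definition 2.1 (Scheduled exclusion).** A *schedule* is a set of pairs $(y,s)\in\mathbb Z\times(0,\infty)$, called rings, with the following properties.

1. Each bond rings finitely often in a bounded time interval.
2. Adjacent bonds never ring simultaneously.
3. For every $T$, there are bonds with no ring in $(0,T]$ arbitrarily far in both directions.

At a ring $(y,s)$ we apply $U_y$ with probability $p$ and $D_y$ with probability $q$, using independent coins. The schedule may be random. It is then independent of the coins and of the initial profile.

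We write $h_t$ for the profile at time $t$, and $\mathbb P_h,\mathbb E_h$ when $h_0=h$. The net current through the bond $x$ is $J_t(x)=h_t(x)-h_0(x)$.

**Definition 2.2 (ASEP$(\theta,c)$).** For bounded $c_y\ge0$, ASEP$(\theta,c)$ is the process in which the bonds ring at independent Poisson times with rates $c_y$. Its generator is

$$\mathcal L=\sum_y c_y(P_y-1).$$

Closed segments and half-lines are obtained by setting some conductances to zero.

### 2.3 Limiting and special cases

i) **Total asymmetry.** At $\theta=0$ we have $\chi=0$. The map $U_y$ commutes with $\wedge$, and $h=\min_z(h(z)+W_z)$. This gives (1.1) pathwise.

ii) **Partial asymmetry.** Let $h$ and $h'$ take the values $(1,0,-1)$ and $(0,0,0)$ at $y-1,y,y+1$. The map $D_y$ fixes both profiles but lowers $h\wedge h'$. The argument in i) therefore fails for $q>0$.

iii) **Stochastic six-vertex model.** A vertex that sends $10$ to $01$ with probability $b_1$, and $01$ to $10$ with probability $b_2=\theta b_1$, acts as $(1-b)+bP_y$ with $b=b_1+b_2$. Definition 2.1 thus includes these models, with inhomogeneous weights, whenever $\sup b<1$.

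## 3 The variational formula

### 3.1 Statement

A *kernel* is a function $K:\mathbb Z\to\mathbb Z$ with increments in $\{0,1\}$ that is constant near $-\infty$ and has slope $1$ near $+\infty$. For every profile $h$, the sum $h+K$ is nonincreasing near $-\infty$ and nondecreasing near $+\infty$. It therefore attains its minimum.

**Theorem 3.1 (Variational formula).** Consider any schedule, deterministic or random. Fix space-time points $(x_i,t_i)$ and integers $b_i$, for $1\le i\le n$. There is a random kernel $K$ such that, for every $h\in\mathcal H$, under $\mathbb P_h$,

$$\min_{1\le i\le n}\,[\,h_{t_i}(x_i)+b_i-\chi_i\,]\ \overset d=\ \min_{y\in\mathbb Z}\,[\,h(y)+K(y)\,].\tag{3.1}$$

The law of $K$ does not depend on $h$. In particular, for each $(x,t)$ there is a random kernel $K_{x,t}$ with

$$h_t(x)-\chi\ \overset d=\ \min_y\,[\,h(y)+K_{x,t}(y)\,]\qquad\text{for all }h\in\mathcal H.\tag{3.2}$$

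The proof is in Section 5.3. By conditioning, both identities extend to random initial profiles, with $K$ independent of $h$.

### 3.2 The law of the kernel

Every kernel satisfies $\min_y[W_z(y)+K(y)]=K(z)$. Hence $K_{x,t}(z)$ has the law of $h_t(x)-\chi$ under $\mathbb P_{W_z}$. More generally, applying (3.2) to $g=\min_j(W_{z_j}-k_j)$ gives

$$\mathbb P\big(K_{x,t}(z_j)\ge k_j\text{ for all }j\big)=\mathbb E_g\,\varphi(h_t(x)).\tag{3.3}$$

So the law of $K_{x,t}$ is unique, and the theorem asserts that the right side of (3.3) is a genuine multivariate survival function.

This function can be expressed through a single process with step initial condition. Let $\zeta$ be the configuration obtained from $W_x$ by running the rings of $(0,t]$ in reverse order. Let $w(y)$ be the number of empty sites of $\zeta$ in $(-\infty,y]$. For ASEP$(\theta,c)$, the configuration $\zeta$ is simply the process at time $t$ started from $W_x$.

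**Proposition 3.2 (The kernel and the step initial condition).** If $h$ has infinitely many empty sites to the right of the origin, then

$$\mathbb P(K_{x,t}\ge-h)=\mathbb E\prod_{y:\ \eta_y=\zeta_y=0}\big(1-\theta^{\,h(y)+w(y)}\big)^+ .$$

The product belongs to the known family of self-duality functions [Sch, BCS, CFG]. We include the short verification.

*Proof.* Call the product $\Delta(h,\zeta)$ and let $S=h+w$. The product runs over the up-steps of $S$, and $S(y)\to\infty$ as $y\to\infty$. For the step configuration $W_x$ it equals $\varphi(h(x))$.

It suffices to show that updating a bond $y$ in $h$ or in $\zeta$ has the same effect on $\Delta$. The finitely many relevant updates can then be moved from $h$ to $\zeta$ one at a time, which reverses their order.

If $\eta_y=\eta_{y+1}$ or $\zeta_y=\zeta_{y+1}$, neither update changes $\Delta$. Otherwise let $s=S(y-1)=S(y+1)$. If $s<0$, there is an up-step to the level $0$ further right, so $\Delta=0$ in all cases.

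If $s\ge0$, the sites $y,y+1$ contribute the factor $1-\theta^s$ when both words are $10$. They contribute $1-\theta^{s+1}$ when both words are $01$, and $1$ when the words differ. Either update replaces this factor by

$$p+q(1-\theta^s)=p(1-\theta^{s+1})+q .\qquad\square$$

**Remark 3.1.** Duality alone does not give Theorem 3.1. For fixed $\zeta$, the function $\Delta(\cdot,\zeta)$ need not even be increasing. The required positivity appears only after averaging over $\zeta$.

### 3.3 Optimality

**Theorem 3.3 (Optimality of the formula).**

(a) Let $\xi$ be an integer-valued variable independent of the dynamics. Suppose that for every finite deterministic schedule there is a random function $K$ with $h_t(0)-\xi\overset d=\inf_y[h(y)+K(y)]$ for all $h$. Then $\xi\overset d=\chi+\xi'$ for some $\xi'$ independent of $\chi$.

(b) Let the bond $y$ have rates $c_yp_y$ and $c_yq_y$, with $p_y+q_y=1$ and bounded $c_y$. Suppose that $c_0c_1>0$ and $p_0\ne p_1$. Then, for all small $t>0$, (3.2) fails at $x=0$ or at $x=1$, for every choice of kernel and of integrable independent shift.

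Part (a) is proved in Section 5.4. It shows in particular that (1.1) itself cannot be recovered for all schedules by changing the coupling.

*Proof of (b).* Reflection combined with particle–hole exchange preserves the order on $\tilde h$ and the direction of the jumps. We may therefore assume $p_1<p_0$.

A formula of the form (3.2) would make $h\mapsto\mathbb E_hh_t(0)$ supermodular, as in Theorem 4.1 below. We show that it is not. Let $F(h)=h(0)$, and take $h$ raisable at $0$ and $2$, with $h(0)=b$.

Neither $F$ nor $\mathcal LF$ depends on $h(2)$. In $\mathcal L^2F$, only the term $c_0c_1P_1P_0F$ does. Hence

$$\nabla_0\nabla_2\,\mathbb E_hh_t(0)=\tfrac12c_0c_1t^2\,\nabla_0\nabla_2P_1P_0F(h)+O(t^3).$$

Put $G=P_0F$, which is a function of $(h(-1),h(1))$. Since $\nabla_0G=0$,

$$\nabla_0\nabla_2P_1G(h)=p_1\nabla_1G(h+e_0+e_2)-q_1\nabla_1G(h-e_1).$$

Here $h(-1)=b+1$. For $h(1)=b-1,\ b,\ b+1$, the values of $G$ are $b,\ b+p_0,\ b+1$. The last display therefore equals $p_1q_0-q_1p_0=p_1-p_0<0$. $\square$

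## 4 Applications to the current

In this section the process is ASEP$(\theta,c)$. We fix $(x,t)$ and write $K=K_{x,t}$.

Let $\overline{\mathcal H}$ be the convex set of real functions $f$ with $f(y-1)-f(y)\in[0,1]$. For $f\in\overline{\mathcal H}$, put

$$m(f)=\min_y[f(y)+K(y)],\qquad \Phi(f)=\mathbb E\,m(f)+\mathbb E\chi .$$

The expectation is finite by (3.2), because $\lfloor f\rfloor\in\mathcal H$ and $|J_t(x)|$ is bounded by a Poisson variable. For $h\in\mathcal H$ we have $\Phi(h)=\mathbb E_hh_t(x)$.

### 4.1 Supermodularity and second class particles

**Theorem 4.1 (Supermodularity and concavity).** The function $\Phi$ is concave on $\overline{\mathcal H}$, and

$$\Phi(h\vee h')+\Phi(h\wedge h')\ge\Phi(h)+\Phi(h').$$

Moreover, let $h=h^1\wedge\dots\wedge h^r$ and $X=h_t(x)-\chi$. Then, for every $a$,

$$\max_j\mathbb P_{h^j}(X<a)\le\mathbb P_h(X<a)\le\sum_j\mathbb P_{h^j}(X<a).$$

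*Proof.* For each $K$, the function $m$ is a minimum of affine functions, so it is concave. It also satisfies

$$m(h\wedge h')=m(h)\wedge m(h'),\qquad m(h\vee h')\ge m(h)\vee m(h').$$

Take expectations for the first two claims, and use a union bound for the last. $\square$

The formula also locates second class particles, as it does for TASEP.

**Proposition 4.2 (Second class particle).** Suppose $\eta_z=0$, and let $Q_t$ be the position of a second class particle started at $z$. Then

$$\mathbb P_h(Q_t>x)=\mathbb P\Big(\min_{y<z}[h(y)+K(y)]<\min_{y\ge z}[h(y)+K(y)]\Big).$$

Consequently, suppose that $\eta'_z=0$, that $h'\ge h$ on $\{y<z\}$, and that $h'\le h$ on $\{y\ge z\}$. Then $Q_t$ is stochastically smaller under $\mathbb P_{h'}$ than under $\mathbb P_h$.

*Proof.* Let $h^+=h+\mathbf 1_{\{y<z\}}$. With common rings and coins, $h_t^+(x)-h_t(x)=\mathbf 1_{\{Q_t>x\}}$.

If $A$ and $B$ denote the two minima in the statement, then

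$$m(h^+)-m(h)=\min(A+1,B)-\min(A,B)=\mathbf 1_{\{A<B\}}.$$

Taking expectations gives the formula. Passing from $h$ to $h'$ increases $A$ and decreases $B$, which gives the comparison. $\square$

For $\eta'\ge\eta$ and homogeneous rates, this comparison is contained in [BS]. Here the two configurations need not be ordered.

### 4.2 Balanced initial conditions

Given $\rho\in[0,1]^{\mathbb Z}$, define $f\in\overline{\mathcal H}$ by $f(0)=0$ and $f(y-1)-f(y)=\rho_y$.

**Definition 4.1 (Balanced law).** The *balanced law* with densities $\rho$ is the law of the configuration of the profile $\lfloor f+V\rfloor$, where $V$ is uniform on $[0,1)$.

Its one-site marginals are $\rho_y$. For constant $\rho$, it gives the regular sequences of Hajek [Ha].

**Theorem 4.3 (Balanced laws maximize the current).** For every initial law with $\mathbb E\eta_y=\rho_y$ for all $y$,

$$\mathbb E\,J_t(x)\le\Phi(f)-f(x).$$

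Equality holds for the balanced law, simultaneously for all $x$, $t$ and $c$. The maximal mean current is a concave function of $\rho$.

*Proof.* Normalize the random initial profile by $h(0)=0$, so that $\mathbb Eh=f$. Since $h$ is independent of $K$,

$$\mathbb E[m(h)\mid K]\le\min_y[f(y)+K(y)]=m(f).$$

This gives the bound.

The kernel is integer-valued, so $m(\lfloor f+V\rfloor)=\lfloor m(f)+V\rfloor$. The average of this quantity over $V$ is $m(f)$. Likewise $\mathbb E\lfloor f(x)+V\rfloor=f(x)$. This proves equality for the balanced law.

Concavity follows from Theorem 4.1, because $f$ is linear in $\rho$. $\square$

### 4.3 The ring and the line

**Theorem 4.4 (Sign of the finite-size correction).** Let $c$ and the initial configuration be periodic with period $L\ge2$. For every $x$ and $t$, the mean current $\mathbb EJ_t(x)$ on the ring $\mathbb Z/L\mathbb Z$ is at least its value on $\mathbb Z$.

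*Proof.* The ring is the process on $\mathbb Z$ in which the bonds of each class $r+L\mathbb Z$ share their clock and their coins.

First suppress all bonds outside $[-n,n]$, so that both processes are finite Markov chains. Let $\mathcal L$ be the generator with independent clocks and $\mathcal L'$ the generator with shared clocks. Put $F(h)=h(x)$ and $\Phi_s=e^{s\mathcal L}F$. The function $\Phi_s$ is supermodular by Theorem 4.1.

For a set $A$ of pairwise non-adjacent bonds, write $U_A=\prod_{y\in A}U_y$. If $y\notin A$ is not adjacent to $A$, then

$$U_Ah\vee U_yh=U_{A\cup\{y\}}h,\qquad U_Ah\wedge U_yh=h.$$

By induction,

$$\Phi_s(U_Ah)-\Phi_s(h)\ge\sum_{y\in A}[\Phi_s(U_yh)-\Phi_s(h)].$$

The same inequality holds for the maps $D_y$, with the roles of $\vee$ and $\wedge$ exchanged. Thus $(\mathcal L'-\mathcal L)\Phi_s\ge0$, and

$$e^{t\mathcal L'}F-e^{t\mathcal L}F=\int_0^te^{(t-s)\mathcal L'}(\mathcal L'-\mathcal L)\Phi_s\,ds\ge0 .$$

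Now let $n\to\infty$. In both processes the truncation almost surely leaves $J_t(x)$ unchanged for large $n$. On $\mathbb Z$ this follows from property 3 of a schedule. On the ring it holds because there are finitely many ring times, and at each of them a disagreement spreads by at most one bond. Since $|J_t(x)|$ is bounded by the number of rings at $x$, dominated convergence applies. $\square$

## 5 Algebraic construction and proof of the variational formula

### 5.1 Insertion operators and commutation relations

**Definition 5.1 (Insertions and singlet derivatives).** For $g\in\mathcal H$, $x\in\mathbb Z$ and $\epsilon\in\{0,1\}$, let

$$(\iota_x^\epsilon g)(y)=\begin{cases}g(y)+1,&y<x,\\ g(x-1)+\epsilon,&y=x,\\ g(y-2),&y>x.\end{cases}$$

For $F:\mathcal H\to\mathbb R$, define

$$\partial_xF(g)=\theta^{-g(x-1)}\big[F(\iota_x^1g)-F(\iota_x^0g)\big].$$

The map $\iota_x^0$ inserts the word $10$ at the sites $x,x+1$, and $\iota^1_x$ inserts $01$. Both keep the heights on the right. Every $h$ raisable at $x$ equals $\iota_x^0g$ for a unique $g$, and then

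$$\nabla_xF(h)=\theta^{h(x)}\,\partial_xF(g).\tag{5.1}$$

Up to a diagonal change of basis, $\partial_x$ pairs $F$ with the quantum group singlet on the two inserted sites. The following lemma is a form of the Temperley–Lieb relations. What matters is that all its coefficients are nonnegative constants.

**Lemma 5.1 (Commutation with updates).**

$$\partial_xP_y=\begin{cases}P_y\,\partial_x,&y\le x-2,\\ \partial_x+q\,\partial_{x-1},&y=x-1,\\ 0,&y=x,\\ \partial_x+p\,\partial_{x+1},&y=x+1,\\ P_{y-2}\,\partial_x,&y\ge x+2.\end{cases}$$

*Proof.* The case $y=x$ holds because $P_xF$ does not depend on $h(x)$. If $|y-x|\ge2$, the update involves neither inserted site. It corresponds to an update of $g$ that leaves $g(x-1)$ unchanged. This gives the first and last cases.

For the other two, put $h=\iota_x^0g$ and $a=g(x-1)$.

Let $y=x+1$, and read the words at the sites $x,x+1,x+2$.

- If $g(x)=a$, the words of $h$ and $h+e_x$ are $100$ and $010$. The update fixes $h$, and $h+e_x=\iota^0_{x+1}g$. Hence
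$$\nabla_xP_{x+1}F(h)=\nabla_xF(h)+p\,\nabla_{x+1}F(\iota^0_{x+1}g).$$
- If $g(x)=a-1$, the words are $101$ and $011$. The update fixes $h+e_x$, and $h=\iota^1_{x+1}g$. Hence
$$\nabla_xP_{x+1}F(h)=\nabla_xF(h)+q\,\nabla_{x+1}F(\iota^0_{x+1}g).$$

Multiply by $\theta^{-a}$ and use $q=p\theta$. In both cases the last coefficient becomes $p\,\theta^{-g(x)}$, as required.

Let $y=x-1$, and read the words at the sites $x-1,x,x+1$.

- If $g(x-2)=a+1$, the words are $110$ and $101$, and $h+e_x=\iota^0_{x-1}g$. The extra term is $p\,\nabla_{x-1}F(\iota^0_{x-1}g)$.
- If $g(x-2)=a$, the words are $010$ and $001$, and $h=\iota^1_{x-1}g$. The extra term is $q\,\nabla_{x-1}F(\iota^0_{x-1}g)$.

After multiplication by $\theta^{-a}$, the coefficient is $q\,\theta^{-g(x-2)}$ in both cases. $\square$

Observations of the height are represented by the multiplication operators

$$M_{y,b}F(h)=\varphi(h(y)+b)\,F(h).$$

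**Lemma 5.2 (Commutation with observations and insertions).**

(a) We have

$$\partial_xM_{y,b}F=\begin{cases}M_{y,b+1}\,\partial_xF,&y<x,\\ M_{x-1,b+1}\big(\partial_xF+\theta^{b+1}F\circ\iota_x^0\big),&y=x,\\ M_{y-2,b}\,\partial_xF,&y>x.\end{cases}$$

(b) The function $\partial_z(F\circ\iota_x^\epsilon)$ is a finite sum, with positive constant coefficients, of functions of the form $(\partial_{z'}F)\circ\iota_{x'}^{\epsilon'}$.

*Proof.* (a) The cases $y\ne x$ follow from the definition of $\iota_x^\epsilon$. For $y=x$, write $a=g(x-1)$ and $F^\epsilon=F(\iota^\epsilon_xg)$. By (2.1),

$$\varphi(a+b+1)F^1-\varphi(a+b)F^0=\varphi(a+b+1)\big[F^1-F^0+\theta^{a+b+1}F^0\big].$$

Multiplying by $\theta^{-a}$ gives the claim.

(b) Denote the argument by $f$.

If $z\le x-2$, then $\iota_x^\epsilon\iota_z^\delta=\iota_z^\delta\iota_{x-2}^\epsilon$ and $(\iota^\epsilon_{x-2}f)(z-1)=f(z-1)+1$. The function is therefore $\theta\,(\partial_zF)\circ\iota_{x-2}^\epsilon$.

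If $z\ge x$, then $\iota_x^\epsilon\iota_z^\delta=\iota_{z+2}^\delta\iota_x^\epsilon$ and $(\iota_x^\epsilon f)(z+1)=f(z-1)$. The function is therefore $(\partial_{z+2}F)\circ\iota_x^\epsilon$.

If $z=x-1$, four letters are inserted in $f$ at the sites $x-1,\dots,x+2$. The derivative compares the two ends of one of the chains

$$1100\to1010\to0110\to0101\quad(\epsilon=0),$$

$$1010\to0110\to0101\to0011\quad(\epsilon=1).$$

Each arrow raises one bond $z'$, and the other two letters form the word $10$ or $01$. The height at $z'$ before the move is $f(x-2)+j$, where $j\in\{0,1\}$ does not depend on $f$. By (5.1), the arrow contributes

$$\theta^{f(x-2)+j}\,(\partial_{z'}F)(\iota_{x-1}^{\epsilon'}f)$$

for the corresponding $\epsilon'$. The factor $\theta^{f(x-2)}$ cancels against the weight in $\partial_{x-1}$. $\square$

### 5.2 An invariant cone

**Definition 5.2 (The cone).** Let $\mathcal C_0$ be the set of nonnegative functions on $\mathcal H$. Define

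$$\mathcal C_k=\{F:\ \partial_xF\in\mathcal C_{k-1}\text{ for all }x\},\qquad \mathcal C=\bigcap_{k\ge0}\mathcal C_k .$$

These sets are convex cones, and $1\in\mathcal C$.

**Proposition 5.3 (Invariance and positivity).**

(a) Each $\mathcal C_k$ is invariant under every $P_y$ and under every map $F\mapsto F\circ\iota_x^\epsilon$.

(b) The cone $\mathcal C$ is invariant under every $M_{y,b}$.

(c) If $F\in\mathcal C_k$ and $h$ is raisable at $y_1<\dots<y_k$, then $\nabla_{y_1}\cdots\nabla_{y_k}F(h)\ge0$.

*Proof.* (a) The claim is clear for $k=0$. The inductive step is given by Lemmas 5.1 and 5.2(b).

(b) We show by induction that $\mathcal C_{\le k}=\bigcap_{j\le k}\mathcal C_j$ is invariant. For $k=0$ this holds because $\varphi\ge0$.

Let $F\in\mathcal C_{\le k}$. Then $\partial_xF$ belongs to $\mathcal C_{\le k-1}$, and so does $F\circ\iota_x^0$ by (a). Lemma 5.2(a) and the inductive hypothesis give $\partial_xM_{y,b}F\in\mathcal C_{\le k-1}$ for all $x$. Since also $M_{y,b}F\ge0$, the claim follows.

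(c) Write $h=\iota^0_{y_k}g$. The other bonds are at most $y_k-2$. Raising them in $h$ is the same as raising them in $g$, and it does not change $h(y_k)$. By (5.1),

$$\nabla_{y_1}\cdots\nabla_{y_k}F(h)=\theta^{h(y_k)}\,\nabla_{y_1}\cdots\nabla_{y_{k-1}}(\partial_{y_k}F)(g).$$

We conclude by induction. $\square$

The conditions in (c) are the ones needed to construct the kernel. They are not preserved by the dynamics on their own. The cone $\mathcal C$ also controls nested insertions, and this is what makes it invariant.

### 5.3 From the cone to the kernel

**Lemma 5.4 (Möbius inversion).** Let $F\in\mathcal C$ depend on finitely many heights. Assume that $F(h)=0$ whenever $h(0)$ is below some constant, and that $F(h+j)\to1$ as $j\to\infty$. Then there is a random kernel $K$ such that

$$F(h)=\mathbb P(h+K\ge0)\qquad\text{for all }h\in\mathcal H .$$

*Proof.* Choose $N$ so that $F$ depends only on the heights in $[-N+1,N-1]$. Let $\mathcal H_N$ be the set of profiles on $[-N,N]$.

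For $g\in\mathcal H_N$, let $\mathrm{Max}(g)$ and $\mathrm{Min}(g)$ be the sets of local maxima and local minima of $\tilde g$, endpoints included. These are the points where $g$ can be lowered or raised within $\mathcal H_N$. Neither set contains two adjacent points, so any subset of either one can be moved simultaneously. Define

$$\mu(g)=\sum_{A\subseteq\mathrm{Max}(g)}(-1)^{|A|}F(g-\mathbf 1_A).$$

If $\mathrm{Max}(g)$ contains an endpoint, then $\mu(g)=0$, because $F$ does not depend on the height there. Otherwise $\mu(g)$ is the mixed difference of $F$ over $\mathrm{Max}(g)$, evaluated at $g-\mathbf 1_{\mathrm{Max}(g)}$. By Proposition 5.3(c), $\mu(g)\ge0$ in all cases.

Next, the substitution $f=g-\mathbf 1_A$ gives

$$\sum_{g\le h}\mu(g)=\sum_{f\le h}F(f)\sum_{A\subseteq R(f)}(-1)^{|A|},\qquad R(f)=\{y\in\mathrm{Min}(f):f(y)<h(y)\}.$$

Only finitely many terms are nonzero, since $F$ vanishes on low profiles.

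We claim that $R(f)$ is nonempty when $f\le h$ and $f\ne h$. Choose $y$ minimizing $\tilde f$ on the set $\{f<h\}$. If a neighbor $y'$ had $\tilde f(y')=\tilde f(y)-1$, then

$$\tilde h(y')\ge\tilde h(y)-1\ge\tilde f(y)+1>\tilde f(y').$$

So $y'$ would also belong to $\{f<h\}$, contradicting minimality. Thus $y\in R(f)$.

The inner sum therefore vanishes unless $f=h$, and

$$F(h)=\sum_{g\le h}\mu(g).$$

Replacing $h$ by $h+j$ and letting $j\to\infty$ shows that $\mu$ is a probability measure.

Sample $G$ from $\mu$ and put $K=-G$ on $[-N,N]$. Extend $K$ by a constant on the left and with slope $1$ on the right. Then $h+K\ge0$ holds on $\mathbb Z$ if and only if it holds on $[-N,N]$. $\square$

*Proof of Theorem 3.1.* Suppose first that the schedule is deterministic. Let $X$ be the left side of (3.1), and set

$$F(h)=\mathbb P_h(X\ge0)=\mathbb E_h\prod_{i=1}^n\varphi\big(h_{t_i}(x_i)+b_i\big).$$

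Take the nearest bonds on either side of all the $x_i$ that do not ring up to time $\max_it_i$. Their heights do not move, so only the finitely many rings between them affect $X$.

List these rings and the $n$ observations in chronological order, placing a ring before an observation made at the same time. By the Markov property,

$$F=A_1A_2\cdots A_r\,1,$$

where each $A_j$ is an operator $P_y$ or $M_{x_i,b_i}$. Proposition 5.3 gives $F\in\mathcal C$.

The function $F$ depends on finitely many heights, and these change by at most $r$ during the evolution. Since $\varphi$ vanishes on the negative integers and tends to $1$, the hypotheses of Lemma 5.4 hold. Let $K$ be the kernel that it provides.

The dynamics commutes with adding an integer to the profile. Hence, for every $a\in\mathbb Z$,

$$\mathbb P_h(X\ge a)=F(h-a)=\mathbb P\big(\min_y[h(y)+K(y)]\ge a\big).$$

This is (3.1).

For a random schedule, the list $(A_1,\dots,A_r)$ takes countably many values, and its law does not depend on $h$. First sample the list, and then sample the corresponding kernel. $\square$

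### 5.4 Minimality of the shift

*Proof of Theorem 3.3(a).* Let $\psi$ be the distribution function of $\xi$. By assumption,

$$\mathbb E_h\psi(h_t(0))=\mathbb E\prod_y\mathbf 1_{\{h(y)+K(y)\ge0\}} .$$

All mixed differences of this function at distinct raisable bonds are therefore nonnegative. We compute one of them for each $n\ge1$.

Let $h$ carry the word $(10)^n$ on the sites $-n+1,\dots,n$, with $h(-n)=k$. It is raisable at the $n$ bonds $-n+1,-n+3,\dots,n-1$. Consider the schedule with rounds $r=1,\dots,n-1$, in which round $r$ updates the bonds

$$-n+1+r,\ \ -n+3+r,\ \ \dots,\ \ n-1-r .$$

For $u:\mathbb Z\to\mathbb R$, let $\Lambda u$ be the mixed difference of $\mathbb E_hu(h_t(0))$ over the $n$ raisable bonds, where $t$ is the end of the schedule. The heights at $\pm n$ remain $k-n$ and $k$. So $\Lambda u$ is a linear combination of $u(k-n),\dots,u(k)$.

*The coefficient of $u(k)$ is positive.* After an update at $y$, the value $\tilde h(y)$ is at most $1$ plus the smaller of its two neighboring values. The final value $\tilde h_t(0)$ is thus at most $n-1$ plus the smallest initial value of $\tilde h$ at the $n$ bonds. These initial values are $2k-n-1$ when not raised and $2k-n+1$ when raised. Hence $h_t(0)=k$ is possible only when all $n$ bonds are raised. In that case it occurs with positive probability.

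*The functional $\Lambda$ annihilates $u(j)=\theta^{mj}$ for $0\le m<n$.* Indeed, $\partial_x$ sends $\theta^{mh(y)}$ to zero if $x\ne y$. If $x=y$, it gives $(\theta^m-1)\,\theta^{(m-1)g(y-1)}$. Every $n$-fold derivative of $\theta^{mh(0)}$ therefore vanishes, so this function and its negative both belong to $\mathcal C_n$. Proposition 5.3(a) and (c) now give $\Lambda u=0$.

By the Vandermonde determinant, these $n$ conditions determine $\Lambda$ up to a constant factor. Writing $Tu(j)=u(j-1)$, we obtain

$$\Lambda u=\kappa\,\Big[\prod_{m=0}^{n-1}(1-\theta^mT)\,u\Big](k),\qquad\kappa>0 .$$

Let $\nu=(1-T)\psi$ be the probability mass function of $\xi$. Since $\Lambda\psi\ge0$ for every $k$, we have

$$\prod_{m=1}^{n-1}(1-\theta^mT)\,\nu\ge0\qquad\text{for every }n .$$

These functions converge in $\ell^1(\mathbb Z)$ to a nonnegative function of total mass $\varphi(0)$. Write the limit as $\varphi(0)\nu'$, where $\nu'$ is a probability mass function. Inverting the product and using Euler's identity,

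$$\nu=\varphi(0)\prod_{m\ge1}(1-\theta^mT)^{-1}\nu'=\sum_{j\ge0}\theta^j\varphi(j)\,T^j\nu' .$$

The last expression is the law of $\chi+\xi'$, where $\xi'$ has law $\nu'$ and is independent of $\chi$. $\square$
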